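\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem*{thmCp}{Theorem C$'$}
\newtheorem*{DMM}{Dynamical Manin--Mumford Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\per}{Per}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
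\newcommand{\bH}{\overline H}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Preperiodic points on curves]{Preperiodic points on curves for plane polynomial maps of small topological degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a finite non-invertible polynomial self-map of the affine plane, defined over a number field, whose topological degree is smaller than its dynamical degree. We prove the dynamical Manin--Mumford conjecture for $f$: a curve carrying infinitely many periodic points is periodic, and a curve carrying infinitely many isolated preperiodic points is preperiodic.

We also prove Xie's Mordell--Lang conjecture for the backward orbits of algebraic points under these maps. Both results come from a rigidity property: a generic orbit of bounded height has only one past of bounded height.
\end{abstract}

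\maketitle
\tableofcontents

\section*{Introduction}

The subject of this paper is the following statement, for non-invertible polynomial maps of the plane.

\begin{DMM}
Let $f$ be an endomorphism of a quasi-projective variety, and let $V$ be an irreducible subvariety.

If the periodic (resp.\ preperiodic) points of $f$ are Zariski dense in $V$, then $V$ is periodic (resp.\ preperiodic).
\end{DMM}

It was proposed by S.-W.~Zhang \cite{Zh} for polarized endomorphisms, and the formulation above is taken from \cite{Xi18}. There are counterexamples \cite{GTZ}, so the problem is to find out, in each natural class of maps, what the exceptions are. This was done by D.~Ghioca, K.~Nguyen and H.~Ye \cite{GNY} for split rational maps, and by J.~Xie \cite{Xi18} for the periodic points of lifts of Frobenius. R.~Dujardin, C.~Favre and M.~Ruggiero \cite{DFR} treated plane polynomial maps that extend to endomorphisms of $\mathbb P^2$, under an assumption on the dynamics at infinity.

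Outside the polarized case, the best understood maps are the polynomial automorphisms of H\'enon type. Dujardin and Favre \cite{DF} showed that a curve with infinitely many periodic points forces the Jacobian to have modulus one, and conjectured that such curves come from time-reversing involutions. Their conjecture has just been proved by T.~Gauthier and Y.~Zhang \cite{GZ}.

\medskip

H\'enon maps belong to a much larger family. For a dominant polynomial map $f:\A^2\to\A^2$, let $\delta$ be its topological degree and $\la=\lim(\deg f^n)^{1/n}$ its dynamical degree. Following V.~Guedj \cite{Gu}, one says that $f$ has \emph{small topological degree} if $\delta<\la$. The ergodic theory of these maps was developed in \cite{DDG}, their behavior at infinity in \cite{FJ11}, and their canonical heights in \cite{JW}. To our knowledge the conjecture has remained open for them whenever $\delta\ge2$.

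We settle it for all finite (that is, proper) maps over number fields. A finite map with $\delta=1<\la$ is of H\'enon type, so we assume $\delta\geq 2$. If some curve $D$ consists entirely of periodic points, then all points of $C\cap f^{-n}(D)$ are preperiodic, whatever the curve $C$, and these should not be counted. We call a preperiodic point \emph{isolated} if its orbit meets no such curve $D$.

\begin{mthm}\label{A}
Let $f$ be a finite polynomial self-map of $\A^2$, defined over a number field, such that $2\le\delta<\la$. Let $C$ be an irreducible curve.

If $C$ contains infinitely many periodic points, then $C$ is periodic. If $C$ contains infinitely many isolated preperiodic points, then $C$ is preperiodic.
\end{mthm}

Thus nothing like time reversal survives in the non-invertible case. The periodic curves of $f$ are finite in number (Proposition \ref{p:curves}), and we denote their union by $\Sigma$. For instance the maps
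\begin{equation}\label{e:example}
(x,y)\longmapsto (y,\,P(y)+Q(x)),\qquad 2\le \deg Q<\deg P,
\end{equation}
have no periodic curve (Remark \ref{r:example}). So if $P$ and $Q$ have algebraic coefficients, every plane curve contains only finitely many initial conditions for which the recurrence $x_{n+1}=P(x_n)+Q(x_{n-1})$ is eventually periodic.

\medskip

Our second result deals with iterated preimages. Let $h$ denote the standard logarithmic height.

\begin{mthm}\label{B}
Let $f$ be as in Theorem \ref{A}.
\begin{enumerate}[\upshape(i)]
\item Let $(b_j)_{j\ge0}$ be a sequence in $\A^2(\Qb)$ with $f(b_{j+1})=b_j$, not contained in $\Sigma\cup\per(f)$. Then $h(b_j)$ is unbounded.
\item If $x\in\A^2(\Qb)\setminus\Sigma$, then every curve meets $\bigcup_{n\ge0}f^{-n}(x)$ in a finite set.
\end{enumerate}
\end{mthm}

For these maps and base points, item (ii) answers a question of S.-W.~Zhang \cite[Question 1.3]{Xi18}. It implies that an irreducible curve containing infinitely many points of a backward orbit $(b_j)$ is periodic. This is Xie's conjecture \cite[Conjecture 1.5]{Xi18} for $f$ over $\Qb$. Regarding (i), Y.~Matsuzawa and K.~Sano \cite{MS} recently constructed a backward orbit of unbounded height for one rational map of small topological degree.

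We do not treat non-proper maps, among which monomial maps are exceptions to the conjecture, nor maps with transcendental coefficients.

Both theorems are deduced from the next one, which says that $f$ is almost injective along long orbits of bounded height.

\begin{mthm}\label{C}
Let $f$ be as in Theorem \ref{A}. For every $B>0$ there exist an integer $N\geq 1$ and a finite union of curves $T$ with the following property.

Let $x,x'\in\A^2(\Qb)$ be such that $f^j(x)$ and $f^j(x')$ have height at most $B$ for $0\le j\le 2N$. If $f^{N+1}(x)=f^{N+1}(x')$ and $f^N(x)\notin T$, then $f^N(x)=f^N(x')$.
\end{mthm}

Here is an outline of the proof. For automorphisms, the arguments of \cite{DF,GZ} use the equidistribution of small points to compare the Green functions of $f$ and $f^{-1}$ along the curve. When $f$ is not invertible, a point has many pasts, and we control the height of only one of them. We therefore work with a whole bi-infinite orbit. A variant of the equidistribution argument of \cite{SUZ,Yu} shows that any field automorphism which carries one generic orbit of bounded height to another preserves \emph{all} heights. If Theorem \ref{C} fails, we obtain in this way a large group of symmetries of the tree of preimages, and there are two cases.

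In the first case the group is the full Galois group. Then we can construct three polynomials of degree about $\la^j$ whose values have height $O(\delta^j)$. As in \cite{DFR}, the smallness of these heights is passed on to a divisor at infinity. There it imposes a linear relation between three functions on the valuative tree, and this relation turns out to be impossible.

In the second case the group is smaller, and its fixed field is an infinite self-similar tower of coverings of the plane. We exclude it by studying its ramification. The use of Abhyankar's lemma is in the spirit of Ritt's theory (compare \cite{Pa}), and the use of the Hodge index theorem is in the spirit of \cite{No}.

\begin{center}$\diamond$\end{center}

Section \ref{s:infinity} contains the geometric material. In \S\ref{s:equi} we prove the invariance of heights and reduce Theorem \ref{C} to the two cases above, which are ruled out in \S\ref{s:total} and \S\ref{s:partial}. Theorems \ref{A} and \ref{B} are proved in \S\ref{s:end}.

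\section{Finite polynomial maps near infinity}\label{s:infinity}

From now on $f$ is as in Theorem \ref{A}. We work over $\Qb\subset\C$, and curves are irreducible.

\subsection{Valuations and classes}
References for this subsection are \cite[Appendix A]{FJ07} and \cite[\S1 and Appendix A]{FJ11}.

A valuation $v$ on $\Qb[x,y]$, trivial on constants, is \emph{at infinity} if it is negative on a generic affine function. It is \emph{normalized} if this value is $-1$. The normalized valuations form a compact tree $\cV$ rooted at $-\deg$. Its ends are the curve valuations and the infinitely singular valuations. The other points are quasimonomial, and are either divisorial or irrational. Branch points are divisorial. The skewness $\alpha:\cV\to[-\infty,1]$ is strictly decreasing. It is rational at divisorial points, irrational at irrational points, and equal to $-\infty$ at curve valuations.

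A real divisor $L$ supported at infinity on some compactification of $\A^2$ will be called \emph{Cartier}. It defines a homogeneous function $v\mapsto L(v)$, continuous on $\cV$ and affine in $\alpha$ along segments near irrational points. The line at infinity $H$ gives the function $1$ on $\cV$. A \emph{class} is a linear form on Cartier divisors. By duality it is also a compatible family of divisors at infinity on all compactifications, that is, a homogeneous function on divisorial valuations.

A valuation $v$ defines a class by $Z_v\cdot L=L(v)$. The classes $Z_v$, $v\in\cV$, are linearly independent, and
\[
Z_v(w)=\alpha(v\wedge w)\qquad (v,w\in\cV).
\]
Let $D=\{P=0\}$ be a curve, and let $v_1,\dots,v_r$ be the orders of vanishing along its branches at infinity. Then $Z_D=\sum Z_{v_i}$ is the class of the closure of $D$, and $Z_D(v)=-v(P)$.

The intersection form extends to a Lorentzian space $\mathrm L^2$ containing the Cartier classes and the nef classes. In particular two orthogonal nef classes are proportional. If $\alpha(v)>-\infty$, then $Z_v$ is continuous on $\cV$, belongs to $\mathrm L^2$, and has square $\alpha(v)$. It is nef when $\alpha(v)\ge0$.

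Since $f$ is finite, $f_*v(P)=v(P\circ f)$ is again a valuation at infinity. Normalizing it, we get a continuous map $f_\bullet:\cV\to\cV$. The operators $f^*$ and $f_*$ on classes are adjoint and satisfy $f_*f^*=\delta$. One has $f^*L(v)=L(f_*v)$ and $f_*Z_v=Z_{f_*v}$. If $w$ is not a curve valuation, the formula for the valuation of a norm gives
\begin{equation}\label{e:pull}
f^*Z_w=\sum_{f_*v=w}m_vZ_v,\qquad \sum m_v=\delta,
\end{equation}
where the $m_v$ are the local degrees of the field extension defined by $f$. When $w$ is infinitely singular, $m_v$ is the index of the value group of $w$ in that of $v$.

\subsection{The eigenvaluation}
The next statement gathers results of Boucksom, Favre and Jonsson: see \cite{BFJ}, \cite[Theorem 7.7]{FJ07}, and \cite[\S2.2, Theorem 3.1, Lemma 7.3]{FJ11}. See also \cite[\S2.3]{JW} for the passage to $\Qb$.

\begin{thm}\label{t:FJ}
\begin{enumerate}[\upshape(1)]
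\item There is $v_*\in\cV$ with $\alpha(v_*)\ge0$ and $f_*v_*=\la v_*$. Set $\theta^-=Z_{v_*}$. There is a non-zero nef class $\theta^+$ of square zero such that $\la^{-n}f^{n*}Z\to(Z\cdot\theta^-)\theta^+$ for all $Z\in\mathrm L^2$. In particular $\la^n\le\deg f^n=O(\la^n)$.
\item There is a smooth compactification $X$ of $\A^2$ on which $v_*$ is centered at a point $p$ where $f$ is holomorphic. In suitable analytic coordinates at $p$, one of the following holds.
\begin{enumerate}[\upshape(a)]
\item The valuation $v_*$ is irrational and monomial, the boundary is $\{z_1z_2=0\}$, and $f$ is monomial. Its matrix has spectral radius $\la\notin\Q$.
\item The valuation $v_*$ is infinitely singular, the boundary is $\{z_1=0\}$, and $f=(z_1^\la,\mu z_1^kz_2+\psi(z_1))$, where $\mu\ne0$, $k\geq1$ and $\psi$ is a polynomial.
\end{enumerate}
\item If $v$ is centered at $p$, then $\la^{-n}f^n_*v$ converges to a positive multiple of $v_*$. If no $f^n_*v$ is centered at $p$, then $H(f_*^nv)=o(\la^n)$.
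\end{enumerate}
\end{thm}

As in \cite{Xi17}, we extend $\theta^+$ to all valuations at infinity by $\theta^+(v)=\lim\la^{-n}H(f^n_*v)$. This function is non-negative and non-increasing on $\cV$. It satisfies $\theta^+(f_*v)=\la\theta^+(v)$, and
\begin{equation}\label{e:conv}
\la^{-n}f^n_*v\longrightarrow\theta^+(v)\,v_*\quad\text{whenever }\theta^+(v)>0 .
\end{equation}
For $v$ centered at $p$ we have $\theta^+(v)=\xi_1v(z_1)+\xi_2v(z_2)$. In case (a), $(\xi_1,\xi_2)$ is a positive eigenvector of irrational slope. In case (b), $\xi_1>0$ and the second term is absent. Hence $\theta^+\ge c\Delta$ for some $c>0$, where $\Delta(v)=v(\mathfrak m_p)$ is the exceptional divisor of the blow-up of $p$.

It also follows that $\{\theta^+>0\}$ is open in $\cV$, and that $\theta^+$ is locally Cartier on this set. Since $\theta^+\le\theta^+(-\deg)\,\la^{-n}f^{n*}H$ for all $n$, the function $\theta^+$ is continuous at its zeros as well.

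We shall use three further facts.
\begin{itemize}
\item[(F1)] \emph{One has $v_*(P)<0$ for every non-constant polynomial $P$.} Indeed $v_*\le0$ on non-zero polynomials because $\theta^-$ is nef. The residue field of $v_*$ is $\Qb$, so $v_*(P)=0$ would give $v_*(P-c)>0$ for some constant $c$.
\item[(F2)] \emph{No iterate of $f$ preserves a rational fibration.} Otherwise the product formula for dynamical degrees \cite{DN} would give $\la\le\delta$.
\item[(F3)] \emph{No non-empty finite union of curves is backward invariant.} Otherwise $f$ would permute these curves, and the equation $P$ of one of them would satisfy $P\circ f^r=cP^m$, against (F2).
\end{itemize}

\subsection{Periodic curves}
For a curve $D$ with branches $v_i$ at infinity, put $\theta^+(D)=\sum\theta^+(v_i)=\lim\la^{-n}\deg f^n_*D$. The arguments of this subsection and the next are close to those of \cite{Xi17}.

\begin{lem}\label{l:limit}
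Let $(D_k)$ be distinct curves with $\theta^+(D_k)/\deg D_k\to0$. Then $Z_{D_k}/\deg D_k$ converges, against every Cartier divisor, to a multiple of $\theta^+$. In particular $\deg f_*D_k/\deg D_k\to\delta/\la$.
\end{lem}

\begin{proof}
Any cluster value $Z$ is nef since the curves are distinct, and $Z\cdot H=1$. From $\theta^+\ge c\la^{-n}f^{n*}\Delta$ we get $Z\cdot f^{n*}\Delta=0$ for all $n$. As $\Delta\cdot\theta^->0$, Theorem \ref{t:FJ}(1) gives $Z\cdot\theta^+=0$, so $Z$ is proportional to $\theta^+$. The last assertion follows from $f_*\theta^+=(\delta/\la)\theta^+$.
\end{proof}

\begin{prop}\label{p:curves}
A curve $D$ is preperiodic if and only if $\theta^+(D)=0$. There are only finitely many periodic curves.
\end{prop}

\begin{proof}
If $D$ is preperiodic then $\deg f^n_*D=O(\delta^n)$, so $\theta^+(D)=0$. If $\theta^+(D)=0$ and the curves $f^k(D)$ are distinct, then by Lemma \ref{l:limit} their degrees are eventually strictly decreasing, which is absurd. If there were infinitely many cycles of curves, choosing a curve of minimal degree in each would contradict the same lemma.
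\end{proof}

\begin{rem}\label{r:example}
For the map \eqref{e:example} one has $\la=\deg P$ and $\delta=\deg Q$. Inspection of the leading terms shows that $\theta^+(v)>0$ unless $\la v(y)=\delta v(x)$. So $\theta^+(v)=0$ implies $v(x\circ f^n)=(\delta/\la)^nv(x)\neq0$ for all $n$. This is impossible for a branch of a curve, whose values are integers. Hence there is no preperiodic curve.
\end{rem}

\subsection{Totally invariant valuations}

\begin{lem}\label{l:vstar}
One has $\alpha(v_*)>0$, and there exists $w\ne v_*$ in $\cV$ with $f_\bullet w=v_*$.
\end{lem}

\begin{proof}
If $\alpha(v_*)=0$, then $f^*\theta^-\cdot\theta^-=\la\alpha(v_*)=0$. So $f^*\theta^-$ is proportional to $\theta^-$, and $v_*$ is its own unique preimage by \eqref{e:pull}. Conversely, if $v_*$ is its own unique preimage, then $f^*\theta^-=(\delta/\la)\theta^-$. Squaring gives $\alpha(v_*)=0$. It remains to exclude that both properties hold.

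If they do, $v_*$ is not irrational, so we are in case (b). Let $\Gamma\subset\Q$ be the value group of $v_*$, scaled so that $v_*(z_1)=1$. By \eqref{e:pull} we have $[\Gamma:\la\Gamma]=\delta$. The valuation $v_*$ is given by a generalized Puiseux series $z_2=\varphi(z_1)$, unique up to conjugation, whose exponents lie in $\Gamma$ and have unbounded denominators \cite[Chapter 4]{FJ04}. By the normal form, if $\beta$ is a non-integral exponent of $\varphi$, then so is $(\beta+k)/\la$. Start from such an exponent other than $k/(\la-1)$, iterate, and take successive differences. We find $\gamma\ne0$ with $\la^{-n}\gamma\in\Gamma$ for all $n$. Hence $\la\Gamma=\Gamma$, contradicting $\delta\ge2$.
\end{proof}

\begin{lem}\label{l:finite}
Suppose that $\theta^+=\sum_{i=1}^rc_iZ_{w_i}$, with $c_i>0$ and distinct $w_i\in\cV$. Then $r=1$, and $w=w_1$ is infinitely singular with $\alpha(w)=0$ and $f_*w=(\delta/\la)w$. Moreover $\delta/\la$ is a rational number whose numerator in lowest terms is at least $2$.
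\end{lem}

\begin{proof}
Since $\theta^+\ge0$ and $\alpha\le1$, each $\alpha(w_i)$ is finite. By \eqref{e:pull} and $f^*\theta^+=\la\theta^+$, the set $\{w_i\}$ is backward invariant. So it is permuted by $f_\bullet$, and $f^{N*}Z_{w_i}=\la^NZ_{w_i}$ for some $N$. By Theorem \ref{t:FJ}(1) each $Z_{w_i}$ is proportional to $\theta^+$. Thus $r=1$, $\alpha(w)=0$ and $f_*w=(\delta/\la)w$.

The valuation $w$ is not irrational since $\alpha(w)=0$. It is not divisorial since $\delta/\la$ is not an integer. So it is infinitely singular, with value group $\Gamma\subset\Q$. By \eqref{e:pull}, $(\delta/\la)\Gamma$ is a subgroup of $\Gamma$ of index $\delta\ge2$, which gives the last assertion.
\end{proof}

\begin{prop}\label{p:tower}
Let $(C_k)_{k\ge0}$ be distinct curves with $f(C_{k+1})=C_k$. Then $f:C_{k+1}\to C_k$ has degree at least $2$ for infinitely many $k$.
\end{prop}

\begin{proof}
Otherwise we may assume that all these maps are birational. The branches at infinity of $C_k$ can then be labeled $v_{1,k},\dots,v_{r,k}$ so that $f_*v_{i,k+1}=v_{i,k}$. Thus $\theta^+(v_{i,k})\to0$. By Lemma \ref{l:limit} and the compactness of $\cV$, Lemma \ref{l:finite} applies.

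Now $w$ is the only zero of the continuous function $\theta^+$, and the $H(v_{1,k})$ are positive integers. So the normalization of $v_{1,k}$ tends to $w$. Cartier divisors are constant near an infinitely singular point of $\cV$, hence $f^*H=\delta/\la$ near $w$. Therefore $H(v_{1,k})=(\delta/\la)H(v_{1,k+1})$ for all large $k$. Such an integer $H(v_{1,k})$ is then divisible by all powers of the numerator of $\delta/\la$, a contradiction.
\end{proof}

\section{Equidistribution along bounded orbits}\label{s:equi}

\subsection{Bounded orbits}
It is convenient to treat a sequence of points as a single point, as in the theory of globally valued fields \cite{GVF}. Fix a non-principal ultrafilter on $\mathbb N$ and let $\Omega$ be the corresponding ultrapower of $\Qb$. It is an algebraically closed field. If $x\in\Omega^r$ is represented by $(x_i)$, put $h(x)=\lim h(x_i)\in[0,\infty]$, the limit being taken along the ultrafilter.

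A \emph{bounded orbit} is a sequence $a=(a_j)_{j\in\Z}$ in $\A^2(\Omega)$ with $f(a_j)=a_{j+1}$ and $\sup_jh(a_j)<\infty$. We write
\[
K_j=\Qb(a_j),\qquad \widehat K=\bigcup_jK_j,
\]
so that $K_{j+1}\subset K_j$ is a finite extension. The \emph{dimension} $d$ of $a$ is the transcendence degree of $K_0$ over $\Qb$. If $d=1$, then $a_j$ is the generic point of a curve $C_j$. Let $\K$ be the algebraic closure of $K_0$ in $\Omega$. The height is finite on $\K$, by the usual bound for the roots of a polynomial.

\begin{thmCp}
Two bounded orbits of dimension $2$ that agree at time $0$ are equal.
\end{thmCp}

This implies Theorem \ref{C}. Indeed, suppose that the latter fails for some $B$, and enumerate all curves. For each $N$, choose a counterexample $x_N,x'_N$ with $T$ the union of the first $N$ curves. Then $a_j=(f^{N+1+j}(x_N))_N$ and $a'_j=(f^{N+1+j}(x'_N))_N$ contradict Theorem C$'$.

\subsection{Invariance of heights}
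Fix a bounded orbit $a$ of dimension $d\in\{1,2\}$.

\begin{prop}\label{p:inv}
An automorphism $\sigma$ of $\K$ over $\Qb$ preserves the height of every tuple in each of the following cases:
\begin{enumerate}[\upshape(i)]
\item $d=2$ and the orbit $\sigma a$ is bounded;
\item $d=1$, the sequence $\deg f^n_*C_0$ is unbounded, and $\sigma$ fixes some $a_j$.
\end{enumerate}
\end{prop}

Let $x\in\K^r$. Choose a finite extension $K'$ of $K_0$ containing $x$, and a projective model of $K'$ on which $[1:x]$ is a morphism to $\mathbb P^r$. Let $\bH(x)$ be the pull-back of $\mathcal O(1)$ with its Weil metric. This is a nef adelic line bundle, and its section $1$ has norm at most $1$ at all places.

Let $\cN$ be the cone of non-negative combinations of these bundles, and extend $h(\bH(x))=h(x)$ linearly. We identify a constant $c\ge0$ with $(c/\log 2)\bH(2)$. Write $(L_1\cdots L_d)$ for geometric and $\langle L_0\cdots L_d\rangle$ for arithmetic intersection numbers. Both are divided by $[K':K_0]$, and the second is also divided by the degree of a number field of definition. They are non-negative on $\cN$ and independent of all choices.

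By Yuan's inequality \cite[Theorem 2.2]{Yu}, which extends to nef bundles by approximation, $L-M$ is arithmetically big as soon as $\langle L^{d+1}\rangle>(d+1)\langle L^dM\rangle$. Its height function is then non-negative outside a proper closed subset. Thus for $L,M\in\cN$ we have
\begin{equation}\label{e:yuan}
\langle L^{d+1}\rangle>(d+1)\langle L^dM\rangle\ \Longrightarrow\ h(L)\ge h(M).
\end{equation}
Taking $M$ constant gives Zhang's inequality
\begin{equation}\label{e:zhang}
\langle L^{d+1}\rangle\le(d+1)(L^d)\,h(L).
\end{equation}

The next lemma, proved below, is the variational argument of \cite{SUZ,Yu} for a varying bundle. See \cite{BaSo} for general results of this kind.

\begin{lem}\label{l:equi}
Let $M_n\in\cN$ satisfy $h(M_n)\to0$ and $\inf(M_n^d)>0$. Suppose that $(M_n^{d-1}L)$ is bounded for each $L\in\cN$. Then for every $L\in\cN$,
\[
h(L)=\lim_n\langle M_n^dL\rangle/(M_n^d).
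\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{p:inv}]
The ratio $\langle M^dL\rangle/(M^d)$ does not change when $\sigma$ is applied to both $M$ and $L$, because $\sigma$ identifies the models. So it suffices to find $M_n$ such that both $M_n$ and $\sigma M_n$ satisfy the assumptions of Lemma \ref{l:equi}.

In case (ii) take $M_n=\bH(a_n)/\deg f^n_*C_0$, along a subsequence where the denominator tends to infinity. It is fixed by $\sigma$ for large $n$.

In case (i) we combine the past and the future, as is done for automorphisms in \cite{Le}, but with different weights:
\[
M_n=\la^{-n}\bH(a_n)+(\delta/\la)^n\bH(a_{-n}).
\]
Then $h(M_n)\to0$. For $i\le j$ one has $(\bH(a_i)\bH(a_j))=\delta^i\deg f^{j-i}$. Hence $(M_n^2)\ge2$, and $(M_n\bH(a_0))=2\la^{-n}\deg f^n$ is bounded. Since the bundle underlying $\bH(a_0)$ is big and $M_n$ is nef, $(M_nL)$ is bounded for each $L$. The same applies to $\sigma M_n$, which is built in the same way from the bounded orbit $\sigma a$.
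\end{proof}

\begin{proof}[Proof of Lemma \ref{l:equi}]
Write $M=M_n$ and let $\e>0$ be small. Applying \eqref{e:zhang} to $M+\e L$ gives
\[
h(L)\ge\frac{\langle M^dL\rangle}{((M+\e L)^d)}-\frac{h(M)}\e .
\]
Next, \eqref{e:yuan} applies to $M+\e c$ and $\e L$ whenever the constant $c$ satisfies $c\,((M^d)-d\e(M^{d-1}L))>\langle M^dL\rangle$. This gives
\[
h(L)\le\frac{\langle M^dL\rangle}{(M^d)-d\e(M^{d-1}L)}+\frac{h(M)}\e .
\]
Let $n\to\infty$, and then $\e\to0$.
\end{proof}

\subsection{Reduction of Theorem C$'$ to two cases}\label{ss:red}
Assume that $d=2$. Let $\cG$ be the group of automorphisms of $\K$ over $\Qb$ that preserve the height of every tuple. The shift $a_j\mapsto a_{j+1}$ extends to an automorphism $\tau$ of $\K$. By Proposition \ref{p:inv}, $\cG$ contains $\tau$ and $\gal(\K/\widehat K)$.

The subgroup $\cG_j=\cG\cap\gal(\K/K_j)$ is closed. Let $F_j$ be its fixed field. Then
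\begin{equation}\label{e:fields}
K_j\subset F_j\subset\widehat K,\qquad \tau F_j=F_{j+1},\qquad F_j=F_kK_j\quad(k\ge j).
\end{equation}
Set $q=[F_0:F_1]\le\delta$. For $k\geq 0$, the orbit $\cG_ka_0$ has $[F_0:F_k]=q^k$ elements.

\begin{prop}\label{p:total}
One has $F_0\ne K_0$.
\end{prop}

\begin{prop}\label{p:partial}
If $q\ge2$, then $F_0/K_0$ is a finite extension.
\end{prop}

These are proved in the next two sections. Let us deduce Theorem C$'$. Let $a'\ne a$ be a bounded orbit with $a'_0=a_0$. There is $\sigma\in\gal(\K/K_0)$ with $\sigma a=a'$, and $\sigma\in\cG_0$ by Proposition \ref{p:inv}. So $F_0\ne\widehat K=\bigcup F_j$, which means that $q\ge2$. Hence $F_0/K_0$ is finite. Computing $[F_0:K_1]$ in two ways gives $q=\delta$.

For large $k$ we have $F_0\subset K_{-k}$, so $F_{-k}=K_{-k}$. Then $[K_{-k}:F_0]=\delta^k=[K_{-k}:K_0]$. Thus $F_0=K_0$, contradicting Proposition \ref{p:total}. \qed

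\section{The totally invariant case}\label{s:total}

\subsection{Proof of Proposition \ref{p:total}}
Assume that $F_0=K_0$. The arithmetic content of this assumption is the following lemma, proved in \S\ref{ss:relation}.

\begin{lem}\label{l:relation}
Let $E$ be a prime divisor at infinity with $\theta^+(\ord_E)>0$. On a suitable compactification containing $E$, the functions $\theta^+$, $\theta^-$ and $f^*\theta^-$ are linearly dependent on the set of quasimonomial valuations whose center lies in $E$.
\end{lem}

By Lemma \ref{l:vstar} we have $\theta^-\ge\alpha(v_*)>0$ on $\cV$, and $v_*$ has a preimage $w\ne v_*$. Choose $w$ so that no preimage of $v_*$ lies in the interior of the segment $I=[v_*,w]$. The function $\theta^+$ is positive at $v_*$ and $w$, hence on $I$ by monotonicity.

We claim that $\rho=f^*\theta^-/\theta^-$ strictly decreases along $I$, from $v_*$ to $w$. By \eqref{e:pull} it is enough to show that $Z_v/Z_{v_*}$ is non-increasing for every $v\in f_\bullet^{-1}(v_*)$, and strictly decreasing for $v=w$. As $t$ goes down from $v_*$ to $v_*\wedge w$, this ratio equals $\max\{1,\alpha(v\wedge v_*)/\alpha(t)\}$. As $t$ goes up from $v_*\wedge w$ to $w$, it equals $\alpha(v\wedge t)/\alpha(v_*\wedge w)$. The claim follows. In particular $\theta^-$ and $f^*\theta^-$ are linearly independent on every subsegment of $I$.

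On the other hand, the three functions are linearly dependent near each interior point of $I$. At a divisorial point this is Lemma \ref{l:relation}. Near an irrational point all three are affine in $\alpha$. By connectedness and continuity there are constants $c,c'$ such that
\[
\theta^+=c\,\theta^-+c'f^*\theta^-\quad\text{on }I.
\]
Dividing by $f^*\theta^-$, we get $c/\rho+c'=\la^{-1}(\theta^+/\theta^-)\circ f_\bullet$. The right hand side has the same value at both ends of $I$, so $c=0$. Thus $\theta^+/\theta^-$ is constant on $f_\bullet(I)$, which contains a non-trivial segment starting at $v_*$.

This is impossible. In case (b) of Theorem \ref{t:FJ}, $\theta^+$ is constant near $v_*$, whereas $\theta^-=\alpha$ on the beginning of such a segment. In case (a), the segment begins with valuations that are monomial in $(z_1,z_2)$. On them $\theta^-$ equals either $\alpha$ or $\alpha(v_*)H$. So it is proportional to a rational linear form in $(v(z_1),v(z_2))$, and $\theta^+$ is not. \qed

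\subsection{Proof of Lemma \ref{l:relation}}\label{ss:relation}

\textbf{Step 1}: three polynomials of small height.

Choose a generic affine function $\ell$. The closure of the line $\{\ell=0\}$ in $X$ avoids $p$, and its branch $v_\ell$ at infinity satisfies $\theta^+(v_\ell)>0$. Define polynomials
\[
Q_j=\ell\circ f^j,\qquad P_j(a_0)=\mathrm N_{K_{-j}/K_0}\,\ell(a_{-j}),\qquad P_j'=P_j\circ f .
\]
Thus $P_j$ is an equation of $f^j_*\{\ell=0\}$. All three have degree $O(\la^j)$. Since $\gal(\K/K_0)$ and $\tau$ preserve heights, their values at $a_0$ have height $O(\delta^j)$.

Take a smooth compactification $X'$ containing $E$, with normal crossing boundary, such that some $f^{j_0}:X'\to X$ is a morphism contracting $E$ to $p$. Blowing up further, we arrange that the centers of the finitely many non-divisorial valuations in $f_\bullet^{-1}(v_*)$ are off $E$. Since $f^j_\bullet v_\ell\to v_*$, for large $j$ the closures of the zero sets of $Q_j$, $P_j$ and $P'_j$ are disjoint from $E$. So near $E$ their divisors are supported on the boundary.

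By \eqref{e:conv}, for a quasimonomial valuation $v$ whose center lies in $E$,
\begin{equation}\label{e:three}
-\la^{-j}\big(v(Q_j),v(P_j),v(P'_j)\big)\longrightarrow\big(c_0\theta^+(v),\,c_1\theta^-(v),\,c_1f^*\theta^-(v)\big),
\end{equation}
where $c_0=-v_*(\ell)>0$ and $c_1=\theta^+(v_\ell)>0$. In particular the three divisors, divided by $\la^j$, converge near $E$.

For $t\in\R^3$ write formally $\Phi_{j,t}=Q_j^{t_1}P_j^{t_2}(P_j')^{t_3}$. Let $\Lambda_j\subset\R^3$ be the rational plane defined by $\ord_E\Phi_{j,t}=0$. These planes converge to a plane $\Lambda$. Let $S\subset E\simeq\mathbb P^1$ be the finite set of points lying on other boundary components. For $t\in\Lambda_j$, the function $\la^{-j}\log|\Phi_{j,t}|$ restricts to a harmonic function $u_{j,t}$ on $E(\C)\setminus S$, with logarithmic singularities at $S$.

\medskip
\textbf{Step 2}: writing $u^+=\max(u,0)$, we have, uniformly for $t,t'$ in the unit ball of $\Lambda_j$,
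\begin{equation}\label{e:energy}
\int_{E(\C)}u_{j,t'}^+\,dd^cu_{j,t}^+=O\big((\delta/\la)^j\big).
\end{equation}
Here $dd^c$ is computed on $E(\C)\setminus S$.

By approximation we may assume that $t$ and $t'$ are rational. We interpret $\bH(\Phi)$ as $\bH(\Phi^m(a_0))/m$ for a common denominator $m$. Put $L_0=\bH(Q_j)$, $L_1=\bH(\Phi_{j,t})$, $L_2=\bH(\Phi_{j,t'})$ and $L=L_0+L_1+L_2$. Then $h(L)=O(\delta^j)$, and $(L^2)\le(L\bH(a_0))^2=O(\la^{2j})$. By \eqref{e:zhang},
\[
\langle L_0L_1L_2\rangle\le\langle L^3\rangle=O(\la^{2j}\delta^j).
\]

Now compute $\langle L_0L_1L_2\rangle$ by the induction formula, using the section $1$ of $L_0$. All terms are non-negative, and we keep only the contribution of $E$, whose multiplicity is $-\ord_EQ_j$. On $E$, use the section $1$ of $L_2$ and keep only the term at one complex embedding. If $f$, $\ell$, $X'$ and $E$ are defined over a number field $\mathbb L$, we obtain
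\[
\langle L_0L_1L_2\rangle\ge\frac{-\ord_EQ_j}{[\mathbb L:\Q]}\;\la^{2j}\int_{E(\C)}u_{j,t'}^+\,dd^cu_{j,t}^+ .
\]
Since $-\ord_EQ_j\sim c_0\theta^+(\ord_E)\la^j$, this proves \eqref{e:energy}.

\medskip
\textbf{Step 3}: passing to the limit.

Suppose that the three limits in \eqref{e:three} are linearly independent. If $t_j\in\Lambda_j$ tends to a non-zero vector of $\Lambda$, then the coefficients of the singularities of $u_{j,t_j}$ converge, and their limits are not all zero. These coefficients determine $u_{j,t_j}$ up to a constant. So, up to additive constants, $u_{j,t_j}$ converges locally uniformly to a non-constant harmonic function.

Fix $e_0\in E(\C)\setminus S$, and choose an orthonormal basis $(t_j,t'_j)$ of $\Lambda_j$ with $u_{j,t_j}(e_0)=0$. Along a subsequence the bases converge, and $u_{j,t_j}$ tends to a non-constant harmonic function $u$ with $u(e_0)=0$. The support of $dd^cu^+$ is the non-empty set $\{u=0\}$. Hence \eqref{e:energy}, applied to $t_j$ and $\pm t'_j$, shows that $u_{j,t'_j}(e_0)$ is bounded. So we may assume that $u_{j,t'_j}\to u'$.

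Every non-trivial combination $u''$ of $u$ and $u'$ is non-constant. By \eqref{e:energy} it satisfies $\int|u|\,dd^c(u'')^+=0$, so $u$ vanishes on $\{u''=0\}$. Pick a point $e_1$ with $u(e_1)\ne0$. The combination $u''=u(e_1)u'-u'(e_1)u$ vanishes at $e_1$, a contradiction. \qed

\section{The partially invariant case}\label{s:partial}

\subsection{Proof of Proposition \ref{p:partial}}
We keep the notation of \S\ref{ss:red} and assume that $q\ge2$. Put $\cG_\infty=\bigcup\cG_k$. This group is normalized by $\tau$.

By a \emph{place} we mean a valuation $\nu$ of $\K$ whose restriction to $K_0$ is proportional to the order of vanishing along a curve of $\A^2$. It then determines a curve $D_j(\nu)$ at each time $j$, and $f(D_j(\nu))=D_{j+1}(\nu)$. Write $\nu(F)$ for the value group of a subfield $F$. The inertia groups are procyclic, so Abhyankar's lemma and \eqref{e:fields} give
\begin{equation}\label{e:abh}
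\nu(F_0)=\nu(F_k)+\nu(K_0)\qquad(k\ge0).
\end{equation}
We rely on two lemmas.

\begin{lem}\label{l:wander}
The extension $F_0/K_0$ is unramified above every non-preperiodic curve.
\end{lem}

The branch curves of $\widehat K/K_0$ are forward images of critical curves, and only finitely many of those images are preperiodic. So the branch curves of $F_0/K_0$ form a finite set $\cB$ of preperiodic curves. By Proposition \ref{p:curves}, their closures in $X$ avoid $p$.

\begin{lem}\label{l:abelian}
The extension $F_0/K_0$ is abelian.
\end{lem}

Since $\A^2$ is simply connected, purity of the branch locus shows that $\gal(F_0/K_0)$ is topologically generated by the inertia groups of the curves in $\cB$. By \eqref{e:abh} with $k=1$, if the inertia group of $f(D)$ is infinite, then so is that of $D$. The curves with infinite inertia thus form a finite backward invariant set, which is empty by (F3). Hence $F_0/K_0$ is finite. \qed

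\subsection{Proof of Lemma \ref{l:wander}}
Suppose that $F_0/K_0$ is ramified at $\nu_0$ and that the curves $D_j=D_j(\nu_0)$ are not preperiodic. Along a non-preperiodic sequence of curves, each critical curve occurs at most once. We normalize the corresponding places by $\nu(K_j)=\Z$ for large $j$. Let $\cP$ be the set of normalized places with $D_j(\nu)=D_j$ for all large $j$. The group $\cG_\infty$ acts on $\cP$.

By \eqref{e:abh}, $F_k/K_k$ is ramified at $\nu_0$ for all $k\ge0$, so we are free to replace $\nu_0$ by $\nu_0\circ\tau^k$. If $\nu\in\cP$ and $D_t(\nu)$ is a critical curve $D$, then $f^{j-t}(D)=D_j$ for large $j$. This determines $t$ in terms of $D$. There are finitely many critical curves, so after a shift we may assume that this situation forces $-m\le t<0$ and $D_0(\nu)=D_0$, for some fixed $m$. Then every $\nu\in\cP$ satisfies
\[
\nu(K_0)=\Z,\qquad\nu(\widehat K)=\nu(K_{-m})\subset\tfrac1e\Z,\qquad\nu(F_k)=\nu(F_0)\quad(k\ge0),
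\]
where $e$ is a fixed integer. Define
\[
\cS=\{\nu\in\cP:\nu(F_0)\ne\Z\}\ \subset\ \cT=\{\nu\in\cP:\nu(\widehat K)\ne\Z\}.
\]
The set $\cS$ contains $\nu_0$ and is $\cG_\infty$-invariant. All $\nu\in\cT$ satisfy $D_0(\nu)=D_0$, and membership in $\cT$ depends only on the curve $D_{-m}(\nu)$.

Let $\widehat A=\bigcup\Qb[a_j]$. This is the integral closure of $\Qb[a_0]$ in $\widehat K$. The formula $\deg_*P(a_j)=-\la^jv_*(P)$ defines an additive degree function on it. By (F1) this function is positive on non-constant elements.

\medskip
\textbf{Step 1}: an element of small degree.

For $k\geq 1$, choose a linear form $\ell$ separating the $q^k$ points of $\cG_ka_0$, and set
\[
\Pi_k=\prod_{b\in\cG_ka_0,\ b\ne a_0}\big(\ell(a_0)-\ell(b)\big).
\]
This is a non-zero integral element of $F_0$, so $\Pi_k\in\widehat A$. We claim that
\begin{equation}\label{e:pi}
\deg_*\Pi_k=O(q^k).
\end{equation}

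Denote by a bar the reduction to the residue field of $\nu_0$, which is an algebraic closure of $\Qb(D_0)$. Let $\mathrm{ht}$ be the function field height on it, normalized relative to $\Qb(D_0)$. For $t\ge0$ we have $\mathrm{ht}(\bar a_t)=\deg f^t_*D_0=O(\la^t)$.

If $\sigma\in\cG_{k+t}$, then $\nu_0\circ\sigma\in\cS$, so $\overline{\sigma a_t}$ is a generic point of $D_t$. It has the same image under $f^k$ as $\bar a_t$. These two points are therefore conjugate over $\Qb(\bar a_{t+k})$, and they have the same height. It follows that $\mathrm{ht}(\overline{\tau^t\Pi_k})=O(q^k\la^t)$, uniformly in $k$ and $t$.

For large $t$, $\tau^t\Pi_k$ is a polynomial in $a_0$. By Proposition \ref{p:curves}, $D_0$ has a branch $v$ at infinity with $\theta^+(v)>0$. By \eqref{e:conv}, the order of the pole of $\overline{\tau^t\Pi_k}$ at $v$ is asymptotic to $\theta^+(v)\la^t\deg_*\Pi_k$. This order is at most the height, which gives \eqref{e:pi}.

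\medskip
\textbf{Step 2}: the set $\cT$ is $\cG_\infty$-invariant.

We first show that for all $\nu_1\in\cT$ and $l\ge m$, some $\nu\in\cS$ agrees with $\nu_1$ on $K_{-l}$. Suppose not, and let $Q$ be an equation of $D=D_{-l}(\nu_1)$. Every normalized place with $D_{-l}(\nu)=D$ then lies in $\cT\setminus\cS$, so it is ramified in $F_{-l}/F_0$. Shifting by $k\ge l$, we see that every place with $D_{k-l}(\nu)=D$ is ramified in $F_{k-l}/F_k$, hence in $F_0/F_k$.

For such a place, some element of the inertia group lies in $\cG_k$ and moves $a_0$, because $F_0=F_k(a_0)$. So $\nu(\Pi_k)>0$, and therefore
\[
\nu(\Pi_k^e)\ge1\ge\nu(Q(a_{k-l})).
\]
Thus $Q(a_{k-l})$ divides $\Pi_k^e$ in $\widehat A$, and $\la^{k-l}|v_*(Q)|\le e\deg_*\Pi_k$. For large $k$ this contradicts \eqref{e:pi}, since $q\le\delta<\la$.

Now $\cG_k$ acts by homeomorphisms on the profinite set of places $\nu\in\cP$ with $D_k(\nu)=D_k$, in which $\cT$ is closed. So the closure $\overline{\cS}\subset\cT$ is $\cG_\infty$-invariant. By the above and compactness, each $\nu_1\in\cT$ agrees on $\widehat K$ with an element of $\overline{\cS}$. The two are then conjugate under $\gal(\K/\widehat K)\subset\cG_0$. Hence $\cT=\overline{\cS}$.

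\medskip
\textbf{Step 3}: an invariant fibration.

Taking a product of suitable powers of the equations of the curves $D_{-m}(\nu)$, $\nu\in\cT$, we find a non-constant $P\in\Qb[a_{-m}]$ with $\nu(P)=1$ on $\cT$ and $\nu(P)=0$ at all other places. Let $N$ be the number of conjugates of $P$ under $\cG_k$. Their product lies in $F_k\subset\widehat K$, and by Step 2 it has the same value as $P^N$ at every place. So it is a constant multiple of $P^N$. Hence $P^N\in F_k$ and $\sigma P\in\Qb^*P$ for all $\sigma\in\cG_k$. Therefore $P$, $\tau P$ and $\tau^2P$ are eigenvectors of $\cG_\infty$.

By (F3), each of these three polynomials in $a_{-m}$ has an irreducible factor that does not divide the previous ones. So they are multiplicatively independent modulo constants. They are algebraically dependent, while eigenvectors with distinct characters are linearly independent. Thus two distinct monomials in them have the same character. Their quotient is a non-constant $\cG_\infty$-invariant function $U\in K_{-m}$.

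The function $\tau U$ is invariant too, and by (F2) it is algebraically independent of $U$. So $a_0$ is algebraic over a field fixed by $\cG_\infty$, and $\cG_\infty a_0$ is finite. This contradicts $\#\cG_ka_0=q^k$. \qed

\subsection{Proof of Lemma \ref{l:abelian}}
Let $W$ be the Galois closure of a finite subextension of $F_0/K_0$, with group $G$. We assume that $G$ is not abelian and seek a contradiction.

For $k\ge1$, view $X$ as a model of $K_k$, and let $Y_k$ be its normalization in $W$. The group $G$ acts on $Y_k$. We claim that the stabilizer of any point above $p$ is abelian. Indeed $F_0=F_kK_0$, so $W\subset W'K_0$ for a finite Galois extension $W'/K_k$ whose affine branch curves lie in $\cB$. Near $p$, $W'$ is branched only along a normal crossing divisor, so its decomposition groups above $p$ are abelian. The stabilizer is a subquotient of such a group.

Define a Cartier divisor $\Delta_y$ at infinity on a model of $W$ for each $y\in Y_k$ above $p$: put $\Delta_y(v)=\Delta(f^k_*v)$ if $v$ is centered at $y$, and $\Delta_y(v)=0$ otherwise. These divisors are exceptional over distinct points. So they are mutually orthogonal and have negative squares. Their sum is the pull-back of $\Delta$, whose square is $-|G|\delta^k$.

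Fix an extension $\omega$ of $-\deg$ from $K_0$ to $W$. For large $k$ its center $y_k$ on $Y_k$ lies above $p$. Along a subsequence, the stabilizer of $y_k$ is a fixed proper subgroup $G'\subset G$. Choose $g\notin G'$ and set
\[
R_k=\la^{-k}(\Delta_{y_k}-\Delta_{gy_k}).
\]
Then $R_k^2\to0$, and $R_k\cdot H=0$ because $H$ is $G$-invariant. By the Hodge index theorem, $R_k\cdot L\to0$ for every divisor $L$ on every smooth model of $W$.

For each of the countably many prime divisors $E$ at infinity, $R_k(\ord_E)$ is bounded by \eqref{e:conv}. Extracting again, we get a coefficientwise limit $R$ that is numerically trivial on every smooth model. An exceptional divisor which is numerically trivial vanishes. So $R$ is Cartier, and it is determined on any smooth model.

Let $R^+=\max(R,0)=\lim\la^{-k}\Delta_{y_k}$. We claim that for every divisorial valuation $v$ at infinity on $W$,
\begin{equation}\label{e:sum}
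\sum_{\gamma\in G}R^+(\gamma v)=|G'|\,\Delta(v_*)\,\theta^+(v).
\end{equation}
Both sides vanish if $\theta^+(v)=0$. Otherwise $\theta^+>0$ on the segment of $\cV$ joining $-\deg$ to the restriction of $v$. By compactness, for large $k$ the image of this segment under $f^k_\bullet$ consists of valuations centered at $p$. By connectedness, all points of the segment have the same center on $Y_k/G$. So $v$ is centered in $Gy_k$, and \eqref{e:sum} follows from \eqref{e:conv}.

Finally, take a smooth model with simple normal crossing boundary. Consider the nodes $E\cap E'$ where $R(\ord_E)>0\ge R(\ord_{E'})$. Attach to each of them the monomial valuation giving the weights $-R(\ord_{E'})$ and $R(\ord_E)$ to the equations of $E$ and $E'$ respectively. Call these valuations $v_1,\dots,v_r$. Since $R\cdot E=0$ for all $E$, we find
\[
R^+\cdot L=\sum_iL(v_i)
\]
for every boundary component $L$. The list $(v_i)$ does not change under blow-ups. Indeed, blowing up such a node creates exactly one node of the same kind, with the same valuation, and other blow-ups create none. So the formula holds for all Cartier divisors at infinity.

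By \eqref{e:sum}, $\theta^+$ is therefore a finite positive combination of classes of quasimonomial valuations. This contradicts Lemma \ref{l:finite}. \qed

\medskip
The proof of Theorems C$'$ and \ref{C} is now complete.

\section{Proof of Theorems \ref{A} and \ref{B}}\label{s:end}

\subsection{Bounded orbits on curves}

\begin{prop}\label{p:dimone}
Let $a$ be a bounded orbit of dimension $1$ such that $\deg f^n_*C_0$ is unbounded. Then all the curves $C_j$ are periodic.

In particular, no bounded orbit passes through the generic point of a non-preperiodic curve.
\end{prop}

\begin{proof}
If some $C_{j_0}$ is not periodic, then the curves $C_j$, $j\le j_0$, are distinct. By Proposition \ref{p:tower}, $K_j\ne K_{j+1}$ for infinitely many of these $j$. For such an index choose $\sigma\in\gal(\K/K_{j+1})$ moving $a_j$. By Proposition \ref{p:inv}(ii), the orbit $\sigma a$ has the same heights as $a$. Theorem \ref{C}, with $B>\sup h(a_i)$, shows that $C_j\subset T$. This cannot hold for infinitely many distinct curves. The last assertion follows from Proposition \ref{p:curves}.
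\end{proof}

To produce bounded orbits we use a maximum principle. It rests on the recursive height inequality of \cite{MW}, which is applied to periodic points in a similar way in \cite{MS}. The proof is given in \S\ref{ss:max}.

\begin{lem}\label{l:max}
Let $C$ be a curve. There exist $N$, $B$ and a finite union $T_0$ of preperiodic curves with the following property. Let $x\in C(\Qb)$, and suppose that the maximum of $h(f^j(x))$ for $0\le j\le m$ is attained at some $j_0\le m-N$. Then $h(f^{j_0}(x))\le B$ or $f^{j_0}(x)\in T_0$.
\end{lem}

\subsection{Proof of Theorem \ref{B}}
(i) Suppose that $h(b_j)$ is bounded. For large $j$ the points $b_j$ lie outside $\Sigma\cup\per(f)$, so they are distinct. Let $\mathbb L$ be a number field over which $f$ is defined. By Northcott's theorem, $\mathbb L(b_j)\ne\mathbb L(b_{j-1})$ for infinitely many $j$. For such $j$, apply Theorem \ref{C} to $b_{j+N}$ and to its image under an element of $\gal(\Qb/\mathbb L(b_{j-1}))$ that moves $b_j$. We get $b_j\in T$ as soon as $j\ge N$.

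So some curve $D$ contains infinitely many points $b_{j_i}$. It is not preperiodic, because $b_j\notin\Sigma$ for large $j$. The bounded orbit $a_n=(b_{j_i-n})_i$ passes through its generic point, contradicting Proposition \ref{p:dimone}.

\smallskip
(ii) Suppose that a curve $C$ contains infinitely many points $y_i$ with $f^{m_i}(y_i)=x$. Take $m_i$ minimal, so that $m_i\to\infty$. Since $x\notin\Sigma$, the orbit segment from $y_i$ to $x$ can meet $T_0$ only within a bounded distance of its end. The points within a bounded distance of the end range over a finite set. So by Lemma \ref{l:max} these segments have uniformly bounded height.

A diagonal extraction gives a backward orbit of $x$ of bounded height. It avoids $\Sigma$ and never returns to $x$, so it is not contained in $\Sigma\cup\per(f)$. This contradicts (i). \qed

\subsection{Proof of Theorem \ref{A}}
We begin with the second assertion. Suppose that $C$ is not preperiodic and contains distinct isolated preperiodic points $x_i$, $i\in\mathbb N$.

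Let $D$ be a periodic curve met by one of their orbits. The return map of $D$ has infinite order. So either it has degree one and finitely many preperiodic points, or it has degree at least two and its preperiodic points have bounded height. Since $f$ is finite, it follows that the points of our orbits lying in $T_0$ have bounded height. By Lemma \ref{l:max}, applied with $m$ large, the orbits of the $x_i$ have uniformly bounded height.

Let $m_i$ be the first time at which the orbit of $x_i$ enters $\Sigma\cup\per(f)$. If $m_i=m$ for infinitely many $i$, then $f^m(C)$ contains infinitely many periodic points whose cycles have bounded height, since it meets $\Sigma$ in a finite set. These cycles define a bounded orbit through the generic point of $f^m(C)$, contradicting Proposition \ref{p:dimone}.

So $m_i\to\infty$, and $a_j=(f^{m_i+j}(x_i))_i$ is a bounded orbit. Let $d$ be its dimension.
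\begin{itemize}
\item If $d=2$, then along the ultrafilter $f^{m_i}(x_i)$ is outside $\Sigma$, hence periodic. The corresponding cycles define a bounded orbit $a'$ with $a'_0=a_0$ and $a'_{-1}\ne a_{-1}$. This contradicts Theorem C$'$.
\item If $d=1$, then $C_{-1}$ is not periodic. The curve $C_0$ is either not preperiodic, or mapped onto a periodic curve containing infinitely many points of our orbits, whose return map then has degree at least two. In both cases $\deg f^n_*C_0$ is unbounded. This contradicts Proposition \ref{p:dimone}.
\item If $d=0$, then $(a_{-j})_{j\ge1}$ is a backward orbit of bounded height in $\A^2(\Qb)$, with $a_{-1}\notin\Sigma\cup\per(f)$. This contradicts Theorem \ref{B}(i).
\end{itemize}
This proves the second assertion.

Now let $C$ be a non-periodic curve with infinitely many periodic points. All but finitely many of them lie outside $\Sigma$. Their cycles then avoid $\Sigma$, so they are isolated. By the above $C$ is preperiodic. Hence these cycles do meet $\Sigma$, a contradiction. \qed

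\subsection{Proof of Lemma \ref{l:max}}\label{ss:max}
Put $M=\la^{-r}f^{2r*}H+(\delta/\la)^rH$. Then $M^2\ge2\delta^r$ and $M\cdot f^{r*}H=O(\delta^r)$. By Siu's criterion, $\kappa M-f^{r*}H$ is big for some $\kappa$ independent of $r$. Fix $r$ so large that $s=\kappa\la^{-r}$ and $t=\kappa(\delta/\la)^r$ satisfy $s+t<1$. Outside a finite union of curves $T_1$ we then have
\[
h(f^r(y))\le s\,h(f^{2r}(y))+t\,h(y)+O(1).
\]

Take $N\ge r$, and let $\eta=h(f^{j_0}(x))$ be the maximum. If $j_0\ge r$ and $f^{j_0-r}(x)\notin T_1$, then $\eta\le(s+t)\eta+O(1)$, so $\eta$ is bounded. Otherwise $f^{j_0}(x)$ lies on a component $D$ of $f^r(T_1)\cup\bigcup_{i<r}f^i(C)$. Let $T_0$ be the union of the preperiodic components.

By Proposition \ref{p:curves}, we can choose $N$ so that $\deg f^N_*D>2\deg D$ for all the other components. On such a curve $h\circ f^N\ge2h-O(1)$. So $\eta\ge2\eta-O(1)$, and again $\eta$ is bounded. \qed

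\begin{thebibliography}{BDHS}

\bibitem[BS]{BaSo} F.~Balla\"y and M.~Sombra, \emph{Approximation of adelic divisors and equidistribution of small points}, arXiv:2407.14978.

\bibitem[BDHS]{GVF} I.~Ben Yaacov, P.~Destic, E.~Hrushovski and M.~Szachniewicz, \emph{Globally valued fields: foundations}, preprint (2024).

\bibitem[BFJ]{BFJ} S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Degree growth of meromorphic surface maps}, Duke Math. J. 141 (2008).

\bibitem[DDG]{DDG} J.~Diller, R.~Dujardin and V.~Guedj, \emph{Dynamics of meromorphic maps with small topological degree III: geometric currents and ergodic theory}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).

\bibitem[DN]{DN} T.-C.~Dinh and V.-A.~Nguy\^en, \emph{Comparison of dynamical degrees for semi-conjugate meromorphic maps}, Comment. Math. Helv. 86 (2011).

\bibitem[DF]{DF} R.~Dujardin and C.~Favre, \emph{The dynamical Manin--Mumford problem for plane polynomial automorphisms}, J. Eur. Math. Soc. 19 (2017).

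\bibitem[DFR]{DFR} R.~Dujardin, C.~Favre and M.~Ruggiero, \emph{On the dynamical Manin--Mumford conjecture for plane polynomial maps}, arXiv:2312.14817.

\bibitem[FJ1]{FJ04} C.~Favre and M.~Jonsson, \emph{The valuative tree}, Lecture Notes in Math. 1853, Springer, 2004.

\bibitem[FJ2]{FJ07} C.~Favre and M.~Jonsson, \emph{Eigenvaluations}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).

\bibitem[FJ3]{FJ11} C.~Favre and M.~Jonsson, \emph{Dynamical compactifications of $\mathbf C^2$}, Ann. of Math. 173 (2011).

\bibitem[GZ]{GZ} T.~Gauthier and Y.~Zhang, \emph{The dynamical Manin--Mumford conjecture for automorphisms of H\'enon type}, arXiv:2611.28843.

\bibitem[GNY]{GNY} D.~Ghioca, K.~D.~Nguyen and H.~Ye, \emph{The dynamical Manin--Mumford conjecture and the dynamical Bogomolov conjecture for split rational maps}, J. Eur. Math. Soc. 21 (2019).

\bibitem[GTZ]{GTZ} D.~Ghioca, T.~Tucker and S.-W.~Zhang, \emph{Towards a dynamical Manin--Mumford conjecture}, Int. Math. Res. Not. (2011).

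\bibitem[G]{Gu} V.~Guedj, \emph{Dynamics of polynomial mappings of $\mathbb C^2$}, Amer. J. Math. 124 (2002).

\bibitem[JW]{JW} M.~Jonsson and E.~Wulcan, \emph{Canonical heights for plane polynomial maps of small topological degree}, Math. Res. Lett. 19 (2012).

\bibitem[L]{Le} C.-G.~Lee, \emph{The equidistribution of small points for strongly regular pairs of polynomial maps}, Math. Z. 275 (2013).

\bibitem[MS]{MS} Y.~Matsuzawa and K.~Sano, \emph{On the height boundedness of periodic and preperiodic points of dominant rational self-maps on projective varieties}, arXiv:2603.09010.

\bibitem[MW]{MW} Y.~Matsuzawa and L.~Wang, \emph{Arithmetic degrees and Zariski dense orbits of cohomologically hyperbolic maps}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem[N]{No} M.~Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ec. Norm. Sup\'er. 16 (1983).

\bibitem[P]{Pa} F.~Pakovich, \emph{On semiconjugate rational functions}, Geom. Funct. Anal. 26 (2016).

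\bibitem[SUZ]{SUZ} L.~Szpiro, E.~Ullmo and S.-W.~Zhang, \emph{\'Equir\'epartition des petits points}, Invent. Math. 127 (1997).

\bibitem[X1]{Xi17} J.~Xie, \emph{The dynamical Mordell--Lang conjecture for polynomial endomorphisms of the affine plane}, Ast\'erisque 394 (2017).

\bibitem[X2]{Xi18} J.~Xie, \emph{Algebraic dynamics of the lifts of Frobenius}, Algebra Number Theory 12 (2018).

\bibitem[Y]{Yu} X.~Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).

\bibitem[Z]{Zh} S.-W.~Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).

\end{thebibliography}

\end{document}
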